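# The streaming complexity of estimating maximum matching size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $(\log\log n)^3$, the space needed to $\alpha$-approximate the maximum matching size in an adversarially ordered, insertion-only graph stream. The answer is $n/(\alpha^2\log n)$ bits, for every $\alpha$ between a universal constant and $n^{1/2-\varepsilon}$. The lower bound holds for the product of space and number of passes. In particular, every $n^{o(1)}$-approximation in $n^{o(1)}$ passes needs $n^{1-o(1)}$ space. The upper bound gives a one-pass constant-factor approximation in $o(n)$ bits. The algorithm starts from the snapshot idea that Saxena, Singer, Sudan and Velusamy developed for Max-DICUT.

## 1. Introduction

The edges of an $n$-vertex graph $G$ arrive in adversarial order, without deletions. Let $\mu(G)$ be its maximum matching size. An *$\alpha$-approximation* outputs a number in $[\mu(G)/\alpha,\mu(G)]$ with probability at least $2/3$. Space is measured in bits, and $\log$ is base 2.

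### Previous results

**Algorithms.** Greedy matching gives a 2-approximation in $O(n)$ bits. A folklore algorithm gives an $O(\sqrt n)$-approximation in polylogarithmic space. Assadi, Khanna and Li [AKL] interpolated between these with an $\alpha$-approximation in $\tilde O(n/\alpha^2)$ space.

Much better bounds are known under extra assumptions. For random edge order, Kapralov, Khanna and Sudan [KKS] obtained a polylogarithmic approximation in polylogarithmic space. After [KMNT], the ratio was recently reduced to a constant [FHMo]. For bounded arboricity, a constant ratio is possible in polylogarithmic space [MV].

**Lower bounds.** The known bounds for insertion-only streams concern ratios below 2:

- Beating $3/2$ needs $\Omega(\sqrt n)$ space [EHLMO].
- Beating $e/(e-1)$ needs $n^{\Omega(1/\log\log n)}$ space (see [AKL]).
- Stronger bounds hold for ratio $1+\varepsilon$, in one pass [BS, AKL] and in several [AKSY, AN].

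If deletions are allowed, one-pass $\alpha$-approximation needs $\Omega(n/\alpha^2)$ space [AKL]. The recent proof that greedy is optimal for semi-streaming matching [AJX] concerns outputting a matching with ratio better than 2.

Proving a space lower bound for polylogarithmic approximation was posed as an open problem in [KKS], and [AKL] asks for the full space–approximation tradeoff. To our knowledge, in insertion-only streams even a randomized 2-approximation in polylogarithmic space had not been ruled out.

### New results

**Theorem 1.** There is a constant $c_0>0$ such that, for $1\le\alpha\le c_0\sqrt n/\log n$, every $p$-pass, $s$-bit $\alpha$-approximation satisfies
$$ps\ \ge\ \frac{c_0\,n}{\alpha^2\log n}.$$
This holds for simple bipartite graphs, even if the left vertices arrive one at a time with all their edges, and even if the algorithm has free access to a random string.

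**Theorem 2.** There is a constant $\alpha_0$ such that, for every fixed $\varepsilon>0$ and all $\alpha_0\le\alpha\le n^{1/2-\varepsilon}$, there is a one-pass $\alpha$-approximation for general graphs using
$$O\!\left(\frac{n\,(\log\log n)^3}{\alpha^2\log n}\right)$$
bits, including all stored randomness.

Thus polylogarithmic space and passes force ratio $\tilde\Omega(\sqrt n)$, and the folklore algorithm is optimal up to logarithmic factors. Adversarial and random edge orders are exponentially separated for constant-factor approximation. Theorem 2 shows that the $\log n$ in Theorem 1 is not an artifact of the proof.

Both theorems also hold for minimum vertex cover size, which equals $\mu$ in bipartite graphs and lies in $[\mu,2\mu]$ in general. We do not optimize constants.

### Approach and credits

Saxena, Singer, Sudan and Velusamy [SSSV] compress a graph to a *snapshot*: a histogram of small subgraphs (edges, in their case), labelled by vertex types. They estimate it from a vertex sample fixed before the stream, treating high degrees separately. For Max-DICUT, they ask whether higher-order snapshots give better algorithms, and whether snapshot algorithms are optimal. Our algorithm applies higher-order snapshots to matching size, and our hard instances can be described in the same terms.

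**For the algorithm,** one vertex sample marks a set of vertices whose removal leaves small degrees. A second sample estimates the snapshot of the remaining graph, with patterns of size about $\log n/\log\log n$. A linear function of this snapshot approximates the matching size.

**For the lower bound,** we construct two random graphs with equal expected snapshots up to order $\Theta(\log n)$ but very different matching sizes. We then show that a small-space algorithm cannot tell them apart. The main new tool is Theorem 3: the acceptance probability of a communication protocol is a bounded *complex-analytic* function of the rate at which the two inputs intersect.

We also borrow the following ideas.

- The input distribution of Section 2 perturbs the disjointness distribution of [BJKS].
- Hiding edges among edges to a few high-degree vertices is familiar from sublinear-time lower bounds [PaRo].
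- Moment matching comes from support-size lower bounds [RRSS, WY]. Lemma 6 is a variant of Špalek's dual polynomial for OR [Š].
- Reducing degrees by greedy matching on a vertex sample comes from parallel algorithms [BHH].
- Lemma 9 uses ideas from work on the matching polynomial [LZ, PaRe, Bar]. Expansions in subgraph counts also appear in [FHMa].
- Section 5 uses vertex sampling and hashing as in [AKL, CCE+].

Apart from textbook facts, the only external result we need is the Heilmann–Lieb theorem, stated in Section 4.

## 2. Protocols are analytic in the intersection rate

For $t\in\mathbb C$, let $\Lambda_t$ be the uniform distribution on the two points $(t,\tfrac12-t)$ and $(\tfrac12-t,t)$ of $\mathbb C^2$.

For real $t\in[0,\frac12]$, define a distribution $\mathcal D_t$ on $\{0,1\}^2$ as follows. Draw $(\xi,\eta)\sim\Lambda_t$, and then draw independent bits $x,y$ with means $\xi,\eta$. Thus
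$$\Pr[x=1]=\Pr[y=1]=\tfrac14,\qquad \Pr[x=y=1]=\theta(t):=t(\tfrac12-t).$$

Fix $K=2\cdot10^5$.

**Theorem 3.** Alice holds $x\in\{0,1\}^N$ and Bob holds $y\in\{0,1\}^N$, where the pairs $(x_i,y_i)$ are independent with law $\mathcal D_t$. Consider a public-coin protocol that communicates at most $c$ bits, including its output. Its acceptance probability is a polynomial $P(t)$, and for every $0<\delta\le1/K$,
$$|P(t)|\le 2^{Kc\delta}\qquad\text{for all complex }|t|\le\delta .$$

The proof rests on an inequality for a single coordinate. Put $r=1+K\delta\in(1,2]$. Let $\nu$ be the probability distribution on $\{0,1\}^2$ with $\Pr[x=1]=\Pr[y=1]=\frac14$ and $\Pr[x=y=1]=100\delta$.

**Lemma 4.** For all affine functions $f,g:\mathbb C\to\mathbb C$ and all complex $|t|\le\delta$,
$$\mathbb E_{(\xi,\eta)\sim\Lambda_t}|f(\xi)g(\eta)|^r\ \le\ \mathbb E_{(x,y)\sim\nu}|f(x)g(y)|^r .$$

*Proof.* By homogeneity, continuity and symmetry, assume $f(z)=1+az$ and $g(z)=1+bz$ with $|b|\le|a|$. Define $\varphi(z)=|1+z|^r-1$ and
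$$X_a=\varphi(ta),\qquad Y_a=\varphi((\tfrac12-t)a),\qquad \Gamma_a=\tfrac12\varphi(a)-X_a-Y_a,$$
and likewise for $b$.

Twice the left side of the lemma is $(1+X_a)(1+Y_b)+(1+Y_a)(1+X_b)$. Twice the right side is $2+\frac12\varphi(a)+\frac12\varphi(b)+200\delta\varphi(a)\varphi(b)$. So we must show
$$X_aY_b+Y_aX_b-200\delta\,\varphi(a)\varphi(b)\ \le\ \Gamma_a+\Gamma_b. \tag{1}$$

Put
$$w(a)=|a|(1+|a|)^{r-1},\qquad \psi(a)=|a|^2(1+|a|)^{r-2}.$$
Viewed as a function on $\mathbb R^2$, $\varphi$ is $C^1$, with $|\nabla\varphi(z)|=r|1+z|^{r-1}$. For $z\ne-1$ its Hessian has eigenvalues $r(r-1)|1+z|^{r-2}$ and $r|1+z|^{r-2}$.

*Step 1: a lower bound on $\Gamma_a$.* On $[0,1]$, the $C^1$ function $u\mapsto\varphi(ua)$ has second derivative at least $(r-1)\psi(a)$, except possibly at one point. Hence
$$\tfrac12\varphi(a)-\varphi(a/2)\ \ge\ \tfrac18(r-1)\psi(a)=25000\,\delta\,\psi(a). \tag{2}$$

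Let $D(z)=\varphi(z)-r\operatorname{Re}z$, so that $D(0)=0$ and $\nabla D(0)=0$. If $|z|\le\frac12$, the Hessian bound gives $|\nabla D(z)|\le4|z|$. If $|z|\ge\frac12$, then $|\nabla D(z)|\le4(1+|z|)^{r-1}$ and $1+|z|\le3|z|$. In both cases
$$|\nabla D(z)|\le12|z|(1+|z|)^{r-2}.$$
The right side increases with $|z|$. So $D$ is Lipschitz with constant $12|a|(1+|a|)^{r-2}$ on the disc $|z|\le|a|$. Since the linear terms cancel,
$$X_a+Y_a-\varphi(a/2)=[D(ta)-D(0)]+[D(a/2-ta)-D(a/2)]\le24\,\delta\,\psi(a).$$
Together with (2), this gives
$$\Gamma_a\ge24976\,\delta\,\psi(a). \tag{3}$$
The same argument gives $\Gamma_b\ge0$.

*Step 2: the cross terms.* On the disc $|z|\le|a|$ we have $|\nabla\varphi|\le2(1+|a|)^{r-1}$. Therefore $|X_a|\le2\delta w(a)$ and $|Y_a|,|\varphi(a)|\le2w(a)$, and likewise for $b$. In particular,
$$X_aY_b+Y_aX_b\le8\delta\,w(a)w(b).$$

Suppose first that $|b|\ge4$, so also $|a|\ge4$. For $|z|\ge4$ we have $|1+z|\ge\frac35(1+|z|)\ge3$, and so
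$$\varphi(z)\ge\tfrac23|1+z|^r\ge\tfrac23\cdot\tfrac9{25}(1+|z|)^r\ge\tfrac15 w(z).$$
Thus $200\delta\varphi(a)\varphi(b)\ge8\delta w(a)w(b)$. The left side of (1) is then at most $0$, so (1) holds.

Suppose instead that $|b|<4$. Then
$$w(b)=\frac{|b|}{1+|b|}(1+|b|)^r\le\frac{25|a|}{1+|a|},$$
so $w(a)w(b)\le25\psi(a)$. The left side of (1) is at most $808\,\delta\,w(a)w(b)\le20200\,\delta\,\psi(a)$. Now (1) follows from (3). ∎

*Proof of Theorem 3.* By averaging over the coins, it suffices to treat a deterministic protocol. Its accepting inputs form a disjoint union of at most $2^c$ rectangles $A\times B$.

Fix one rectangle, and let $f,g$ be the multilinear extensions to $\mathbb C^N$ of the indicators of $A,B$. For real $t\in[0,\frac12]$, the probability of the rectangle is
$$P_{A\times B}(t)=\mathbb E_{(\xi,\eta)\sim\Lambda_t^{N}}\,[f(\xi)g(\eta)].$$
The right side is a polynomial in $t$, and we use it to define $P_{A\times B}$ on all of $\mathbb C$.

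Let $|t|\le\delta$. When all other coordinates are fixed, $f$ is affine in $\xi_i$ and $g$ is affine in $\eta_i$. So Lemma 4 lets us replace $\Lambda_t$ by $\nu$ one coordinate at a time. With Jensen's inequality, this gives
$$|P_{A\times B}(t)|^r\le\mathbb E_{\Lambda_t^N}|f(\xi)g(\eta)|^r\le\mathbb E_{\nu^N}|f(x)g(y)|^r=\nu^N(A\times B).$$
The $\nu^N$-measures of disjoint rectangles sum to at most 1. By Hölder's inequality,
$$|P(t)|\le\sum_{A\times B}\nu^N(A\times B)^{1/r}\le(2^c)^{1-1/r}\le2^{Kc\delta}.\qquad∎$$

## 3. The lower bound

### 3.1 The random graphs

Let $\pi$ be a finitely supported distribution on $[0,\frac14]$. The random bipartite graph $\mathcal G(\pi)$ has left vertices $u_1,\dots,u_m$ and right side $R=[N]\times[q]$. We call $\{i\}\times[q]$ the $i$th *block*.

In each block $i$, independently choose a uniformly random *hub* $(i,h_i)$. Each left vertex independently draws a parameter $t\sim\pi$. Then, independently for each block $i$, it receives:

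- no edge into the block, with probability $\frac34$;
- an edge to the hub $(i,h_i)$, with probability $\frac14-\theta(t)$;
- a *stray* edge to a fresh uniformly random vertex of the block, with probability $\theta(t)$.

A stray edge may happen to end at the hub. The graph is simple, since a left vertex has at most one edge into each block. The stream lists the edges of $u_1$ in block order, then those of $u_2$, and so on.

Given the hubs, the probability that a left vertex has $j$ prescribed edges is a polynomial of degree at most $2j$ in its parameter. So if $\pi_0,\pi_1$ have the same first $L$ moments, then $\mathcal G(\pi_0)$ and $\mathcal G(\pi_1)$ have the same expected snapshot for patterns with up to $L/2$ edges. The next lemma shows that this condition fools every small-space algorithm.

**Lemma 5.** Let $0<\tau\le1/(4K)$. Let $\pi_0,\pi_1$ be supported on $[0,\tau]$ and have the same first $L$ moments. For any $p$-pass, $s$-bit algorithm, the acceptance probabilities on $\mathcal G(\pi_0)$ and $\mathcal G(\pi_1)$ differ by at most
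$$m\cdot4^{-L}\cdot2^{4K\tau(2ps+1)}.$$

*Proof.* In hybrid $j$, the vertices $u_1,\dots,u_j$ draw their parameters from $\pi_1$ and the other left vertices draw theirs from $\pi_0$. Fix $j\ge1$. Let $P(t)$ be the acceptance probability in hybrid $j$ when the parameter of $u_j$ is set to $t$. Hybrids $j$ and $j-1$ differ in acceptance probability by $\mathbb E_{\pi_1}P-\mathbb E_{\pi_0}P$.

We realize $P(t)$ by a protocol on inputs $(x,y)\sim\mathcal D_t^N$. Publicly draw independent uniform $z_i,z_i'\in[q]$ for all $i\in[N]$.

- Alice gives $u_j$ an edge to $(i,z_i)$ for each $i$ with $x_i=1$.
- Bob sets $h_i=z_i$ if $y_i=0$, and $h_i=z_i'$ if $y_i=1$. Using these hubs and further public coins, he generates the edges of all other left vertices as in hybrid $j$.

Conditional on any value of $(x_i,y_i)$, the hub $h_i$ is uniform. There are three cases.

- With probability $\frac34$, $x_i=0$, and $u_j$ has no edge into block $i$.
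- With probability $\frac14-\theta(t)$, $(x_i,y_i)=(1,0)$, and its edge goes to the hub.
- With probability $\theta(t)$, $(x_i,y_i)=(1,1)$, and its edge goes to a uniform vertex independent of the hub.

The blocks are independent, so the graph has exactly the required law.

Alice's edges are consecutive in the stream. The players simulate each pass by sending the memory state from Bob to Alice and back, using public coins for the algorithm's randomness. With the output bit, this costs $c=2ps+1$ bits.

Apply Theorem 3 with $\delta=4\tau$, and write $P(t)=\sum_kP_kt^k$. Cauchy's estimate gives $|P_k|\le2^{4K\tau c}(4\tau)^{-k}$. The $k$th moments of $\pi_0,\pi_1$ agree for $k\le L$, and differ by at most $\tau^k$ for $k>L$. Hence
$$|\mathbb E_{\pi_1}P-\mathbb E_{\pi_0}P|\le2^{4K\tau c}\sum_{k>L}4^{-k}\le2^{4K\tau c}\,4^{-L}.$$
Summing over $j=1,\dots,m$ proves the lemma. ∎

### 3.2 Matching the moments

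**Lemma 6.** For every real $M\ge4$ and integer $L\ge1$, there are finitely supported random variables $\lambda_0,\lambda_1\in[0,ML^2]$ with the same first $L$ moments, such that $\lambda_1\ge1$ always and $\Pr[\lambda_0\ne0]\le4/M$.

*Proof.* Use the interpolation nodes $Mj^2$ for $j=0,\dots,L$. Every polynomial $F$ of degree at most $L$ satisfies
$$F(1)=\sum_{j=0}^L\ell_jF(Mj^2),\qquad\text{where }\ \ell_j=\prod_{\substack{0\le i\le L\\ i\ne j}}\frac{1-Mi^2}{Mj^2-Mi^2}. \tag{4}$$
Here $\ell_0=\prod_{i=1}^L(1-1/(Mi^2))>0$. For $j\ge1$,
$$|\ell_j|\le\frac1{Mj^2}\prod_{\substack{1\le i\le L\\ i\ne j}}\frac{i^2}{|i^2-j^2|}=\frac1{Mj^2}\cdot\frac{2(L!)^2}{(L-j)!\,(L+j)!}\le\frac2{Mj^2}.$$
Taking $F=1$ in (4) shows that
$$\Sigma:=\sum_{\ell_j>0}\ell_j=1+\sum_{\ell_j<0}|\ell_j|\ge1.$$

Let $\lambda_0=Mj^2$ with probability $\ell_j/\Sigma$, for each $j$ with $\ell_j>0$. Let $\lambda_1=1$ with probability $1/\Sigma$, and $\lambda_1=Mj^2$ with probability $|\ell_j|/\Sigma$ for each $j$ with $\ell_j<0$.

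The moments agree by (4). Since $\ell_0>0$, we have $\lambda_1\ge1$. Finally, $\Pr[\lambda_0\ne0]\le\sum_{j\ge1}2/(Mj^2)\le4/M$. ∎

### 3.3 Proof of Theorem 1

We take $c_0$ sufficiently small, which also forces $n$ to be large. Set
$$m=\lfloor n/3\rfloor,\quad N=\Big\lfloor\frac m{100\alpha}\Big\rfloor,\quad q=\lceil m/N\rceil,\quad M=4000\alpha,\quad L=\lceil\log m\rceil .$$
Then $m\le|R|\le2m$. Add isolated vertices to reach $n$ vertices in total.

Let $\pi_0,\pi_1$ be the laws of $\lambda_0/N$ and $\lambda_1/N$ from Lemma 6. They are supported on $[0,\tau]$, where
$$\tau=ML^2/N=\Theta(\alpha^2\log^2n/n).$$
Since $c_0$ is small, $\tau\le1/(4K)$.

**The matching in $\mathcal G(\pi_0)$ is small.** A left vertex with parameter $0$ is adjacent only to hubs. So the hubs and the left vertices with nonzero parameter form a vertex cover. By Markov's inequality, with probability at least $9/10$,
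$$\mu\le N+\frac{40m}M\le\frac m{50\alpha}.$$

**The matching in $\mathcal G(\pi_1)$ is large.** Every parameter lies in $[1/N,1/4]$, so $\theta(t)\ge1/(4N)$. Each left vertex therefore has a stray edge with probability at least $1-e^{-1/4}>1/5$.

Let each left vertex that has stray edges select one of them uniformly. The selections of different left vertices are independent, and a selected endpoint is uniform in $R$. The number $J$ of distinct selected endpoints is at most $\mu$. Since $|R|\ge m$,
$$\mathbb EJ\ge|R|\big(1-e^{-m/(5|R|)}\big)\ge0.18\,m.$$
Changing one vertex's selection changes $J$ by at most 1. By McDiarmid's inequality, $\mu\ge m/10$ with probability $1-e^{-\Omega(m)}$.

**Conclusion.** Run an $\alpha$-approximation, and accept if its output is at least $m/(10\alpha)$. The acceptance probabilities on the two distributions differ by at least
$$\tfrac23-o(1)-\big(\tfrac13+\tfrac1{10}\big)\ge\tfrac15.$$
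Since $m4^{-L}\le2^{-L}$, Lemma 5 gives $4K\tau(2ps+1)\ge L-3$. Therefore
$$ps=\Omega(L/\tau)=\Omega\!\left(\frac n{\alpha^2\log n}\right).\qquad∎$$

The proof is unchanged if the left vertices arrive in a uniformly random order, since the players can choose that order publicly.

## 4. A constant factor in $o(n)$ bits

**Proposition 7.** Let $B$ be an $n$-vertex bipartite graph with known sides, given as a stream in which edges may repeat. There is a one-pass algorithm using $O(n(\log\log n)^3/\log n)$ bits whose output $Z$ satisfies $\mu(B)/8\le Z\le202\,\mu(B)$ with probability at least $0.9$.

### 4.1 Removing high degrees

Before the stream, put each vertex in a set $S$ independently with probability $\beta$. All vertices start unmarked. We apply the following rule.

> When an edge arrives, each endpoint becomes marked if the other endpoint was an unmarked member of $S$ just before the arrival.

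Marks are permanent. A repeated edge changes no marks, so in the analysis we may assume that the stream has at most $n^2$ edges. Let $X$ be the final set of marked vertices.

**Lemma 8.**

(a) $\mathbb E|X|\le2\mu(B)$.

(b) With probability at least $1-n^3(1-\beta)^\Delta$, after every prefix of the stream, the graph seen so far induces maximum degree at most $\Delta$ on the unmarked vertices.

*Proof.* Fix a vertex $v$ and a set $S_0\not\ni v$. Compare the runs with $S=S_0$ and $S=S_0\cup\{v\}$. We claim:

$(*)$ *The vertex $v$ is marked at the same time in both runs (possibly never). Before that time, the marks on $S_0$ agree in the two runs.*

This follows by induction over the stream. An edge that avoids $v$ has the same effect on $S_0$ in both runs. An edge from $v$ to an unmarked member of $S_0$ marks $v$ in both runs. Any other edge at $v$ changes no mark on $S_0\cup\{v\}$.

(a) By $(*)$, the events $v\in X$ and $v\in S$ are independent. So $\mathbb E|X\cap S|=\beta\,\mathbb E|X|$.

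Members of $S$ become marked in adjacent pairs, so $X\cap S$ is the vertex set of a matching in $B[S]$. By König's theorem, $B$ has a vertex cover $C$ of size $\mu(B)$. Then $|X\cap S|\le2|C\cap S|$, and the right side has expectation $2\beta\mu(B)$.

(b) Fix a prefix and a vertex $u$. Let $W(S)$ be the set of vertices on the side opposite $u$ that are unmarked after the prefix.

Take $v\in W(S)$ and change whether it belongs to $S$. By $(*)$, the marks on $S\setminus\{v\}$ are unchanged throughout the prefix. The marks on the side opposite $u$ are determined by the history of marks of the sampled vertices on $u$'s side. So $W(S)$ does not change.

The sample space is therefore partitioned into subcubes. On each subcube, $W=W(S)$ and $S\setminus W$ are fixed, while $S\cap W$ is arbitrary. Conditional on a subcube, the vertices of $W$ lie in $S$ independently with probability $\beta$.

If $u$ has a neighbour in $W\cap S$ within the prefix, then $u$ is marked. So the probability that $u$ is unmarked and has at least $\Delta$ unmarked neighbours is at most $(1-\beta)^\Delta$. A union bound over vertices and prefixes finishes the proof. ∎

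### 4.2 A snapshot of order $O(\sqrt\Delta)$ suffices

**Lemma 9.** Let $\Delta\ge2$ and $k=\lceil\sqrt{2\Delta}\rceil$. For a graph $H$, let $\mathcal T(H)$ be the family of nonempty vertex sets of size at most $2k$ that induce connected subgraphs. There are coefficients $\kappa(F)$, depending only on $\Delta$ and the graph $F$, with $|\kappa(F)|\le8^k$, such that every $H$ of maximum degree at most $\Delta$ satisfies
$$\tfrac14\mu(H)\ \le\sum_{T\in\mathcal T(H)}\kappa(H[T])\ \le\ \tfrac32\mu(H).$$

*Proof.* Let $m_j(H)$ be the number of matchings with $j$ edges. The Heilmann–Lieb theorem [HL] states that, if $H$ has maximum degree at most $\Delta$, then
$$\sum_jm_j(H)z^j=\prod_{i=1}^{\mu(H)}(1+y_iz)\qquad\text{with real }\ 0<y_i\le4(\Delta-1).$$
Taking the logarithmic derivative at $z=1$ shows that a uniformly random matching has expected size
$$\bar\mu=\sum_i\frac{y_i}{1+y_i}.$$

For any edge $uv$, the probability that neither endpoint is matched equals the probability that $uv$ is in the matching. This is at most the probability that both endpoints are matched. Hence $\Pr[u\text{ matched}]+\Pr[v\text{ matched}]\ge1$. Summing over the edges of a maximum matching gives
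$$\mu(H)/2\le\bar\mu\le\mu(H).$$

Let $\mathsf C_k$ be the Chebyshev polynomial of the first kind of degree $k$. Put
$$E(y)=\frac{\mathsf C_k(1-y/(2\Delta))}{\mathsf C_k(1+1/(2\Delta))},\qquad Q(y)=\frac{y\,(1-E(y))}{1+y}.$$
Since $E(-1)=1$, the function $Q$ is a polynomial of degree $k$, and $Q(0)=0$. Since $\mathsf C_k(1+1/(2\Delta))\ge1+k^2/(2\Delta)\ge2$, we have $|E|\le\frac12$ on $[0,4\Delta]$. Therefore
$$\Phi(H):=\sum_iQ(y_i)\in\big[\tfrac14\mu(H),\tfrac32\mu(H)\big].$$

It remains to expand $\Phi$ in subgraph counts. Define
$$\kappa(F)=\sum_{U\subseteq V(F)}(-1)^{|V(F)\setminus U|}\,\Phi(F[U]).$$
By Möbius inversion, $\Phi(H[U])=\sum_{T\subseteq U}\kappa(H[T])$. So the numbers $\kappa(H[T])$ are the coefficients of $U\mapsto\Phi(H[U])$, viewed as a multilinear polynomial in the indicator vector of $U$. The coefficient of the empty set is zero.

The function $U\mapsto m_j(H[U])$ has degree at most $2j$. By Newton's identities, $\sum_iy_i^j$ is a fixed polynomial in $m_1,\dots,m_j$, of total weight $j$ when $m_i$ is given weight $i$. Thus $U\mapsto\Phi(H[U])$ has degree at most $2k$, and $\kappa(H[T])=0$ whenever $|T|>2k$.

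The matching polynomial is multiplicative over disjoint unions, so $\Phi$ is additive over them. Hence the alternating sum $\kappa(F)$ vanishes when $F$ is disconnected. It follows that $\Phi(H)=\sum_{T\in\mathcal T(H)}\kappa(H[T])$.

Finally, if $F$ has at most $2k$ vertices, then $|\kappa(F)|\le4^k\cdot\frac32k\le8^k$. ∎

### 4.3 Proof of Proposition 7

We may assume that $n$ exceeds a large constant, since otherwise we can store the graph. Write $\ell=\log\log n$. Let
$$\beta=\frac{40000\,\ell^2}{\log n},\qquad\gamma=\frac1{\log^5n},$$
each rounded up to a power of two. Put $\Delta=\lceil4\ln n/\beta\rceil$ and $k=\lceil\sqrt{2\Delta}\rceil$. For large $n$,
$$\Delta+1\le\log^2n,\qquad k\le\frac{3\log n}{200\,\ell}. \tag{5}$$

**Small matchings.** Run greedy matching until it holds $\lceil n/\log^2n\rceil$ edges. If it never reaches this size, output its size, which is a 2-approximation. Otherwise $\mu(B)\ge n/\log^2n$, and we use the following procedure, run in parallel.

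**The main procedure.**

1. Sample independent vertex sets $S$ and $S'$ at rates $\beta$ and $\gamma$. Abort if $|S|>2\beta n$ or $|S'|>2\gamma n$.
2. Run the marking rule defined by $S$, storing marks only for $S\cup S'$. This is possible because the rule consults only marks on $S$.
3. Maintain the subgraph induced by the unmarked vertices of $S'$, discarding repeated edges. Delete a vertex's edges when it becomes marked. Abort if, after an edge is processed, a stored degree exceeds $\Delta$.
4. Let $H=B-X$. Output
$$Z=\frac{|X\cap S'|}\gamma+\sum_{T\in\mathcal T(H),\ T\subseteq S'}\frac{\kappa(H[T])}{\gamma^{|T|}}. \tag{6}$$

**Space.** Store $S$ by encoding the gaps between its consecutive members, using $O(1+\log g)$ bits for a gap $g$. By concavity, this takes
$$O(\beta n\log(1/\beta))=O(n\ell^3/\log n)$$
bits, and the marks on $S$ take $O(\beta n)$ more. The set $S'$, its marks and its stored edges take $O(\gamma n\Delta\log n)=O(n/\log^2n)$ bits. The greedy matching takes $O(n/\log n)$ bits. Expression (6) depends only on stored data, and can be evaluated by enumeration in polylogarithmic extra space.

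**Correctness.** By Lemma 8 and the Markov and Chernoff inequalities, with probability $0.99-o(1)$ there is no abort, $H$ has maximum degree at most $\Delta$, and $|X|\le200\mu(B)$.

Fix an $S$ with the last two properties, and consider (6) over the choice of $S'$. Its mean is $|X|+\Phi(H)$. Since $\mu(B)\le|X|+\mu(H)$, this mean lies in $[\mu(B)/4,\ 201.5\,\mu(B)]$.

The first term of (6) has variance at most $n/\gamma$.

In the sum, terms with disjoint sets $T$ are independent. Any two terms have covariance at most $64^k\gamma^{-2k}$. A connected set of at most $2k$ vertices containing a given vertex $v$ is the vertex set of a $4k$-step walk from $v$, with pauses allowed. So at most $(\Delta+1)^{4k}$ sets of $\mathcal T(H)$ contain $v$. By (5), the variance of the sum is at most
$$n(\Delta+1)^{8k}\,64^k\gamma^{-2k}\le n\,2^{32k\ell}\le n^{3/2}.$$

By Chebyshev's inequality, $Z$ is within $n^{0.8}$ of its mean with probability $1-o(1)$. Since $\mu(B)\ge n/\log^2n$, this error is at most $\mu(B)/8$. ∎

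## 5. Proof of Theorem 2

Let $\alpha_0=2^{24}$, and let $\rho\le1$ be the power of two in $[\alpha_0/\alpha,\,2\alpha_0/\alpha)$. Output $0$ on the empty stream. Otherwise write $\mu=\mu(G)\ge1$. For the analysis, fix a maximum matching $M^*$. Its $2\mu$ endpoints form a vertex cover $C$.

We compute two estimates. Each uses a 4-wise independent hash function stored in $O(\log n)$ bits.

**An estimate for large matchings.** Let $b$ be the least power of two that is at least $100\rho^2n$. The hash function keeps each vertex with probability $\rho$, and gives each kept vertex a uniform label in $\{0,1\}\times[b]$. An edge *survives* if both endpoints are kept and their labels have different first coordinates.

The label pairs of the surviving edges form a stream for a bipartite graph $B$ on $2b$ vertices. Apply Proposition 7 to $B$, and put $Z_1=Z/\rho$.

The labels of the kept vertices of $C$ cover $B$. By Markov's inequality, $\mu(B)\le200\rho\mu$ with probability at least $0.99$.

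Now suppose $\mu\ge800/\rho^2$, and put $a=\rho^2\mu/2\ge400$. The edges of $M^*$ survive pairwise independently, each with probability $\rho^2/2$. By Chebyshev's inequality, at least $a/2$ of them survive, with probability at least $0.99$.

The expected number of pairs of surviving edges of $M^*$ that share a label is at most
$$\binom\mu2\Big(\frac{\rho^2}2\Big)^2\frac2b\le\frac{a^2}b\le\frac a{400}.$$
So with probability at least $0.99$ there are at most $a/4$ such pairs. Deleting one edge from each pair shows that $\mu(B)\ge a/4=\rho^2\mu/8$.

Thus, with probability at least $0.87$,
$$Z_1\le40400\,\mu,\qquad\text{and}\qquad Z_1\ge\rho\mu/64\ \text{ if }\mu\ge800/\rho^2 .$$

**An estimate for small matchings.** This is a version of the folklore algorithm. Let $\bar n$ be the power of two in $[n,2n)$, and hash the vertices uniformly by $g:V\to[\bar n]$. Maintain
$$g^*=\min_{uv\in E(G)}\max\{g(u),g(v)\},$$
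and put $Z_2=\bar n/g^*$.

If $Z_2>200\mu$, then some $v\in C$ has $g(v)<\bar n/(200\mu)$. This has probability at most $0.01$.

Let $d=\lceil10\bar n/\sqrt\mu\rceil\le11\bar n/\sqrt\mu$. If $d\ge\bar n$, then $g^*\le d$ trivially. Otherwise each edge of $M^*$ has both hash values at most $d$ with probability at least $100/\mu$, and these events are pairwise independent. By Chebyshev's inequality, $g^*\le d$ with probability at least $0.99$. In that case $Z_2\ge\sqrt\mu/11$.

Thus, with probability at least $0.98$,
$$Z_2\le200\,\mu,\qquad\text{and}\qquad Z_2\ge\rho\mu/319\ \text{ if }\mu<800/\rho^2 .$$

**Combining the estimates.** Output $\max\{Z_1,Z_2\}/40400$. Since $319\cdot40400<\alpha_0$, with probability at least $0.85$ the output lies in $[\rho\mu/\alpha_0,\ \mu]\subseteq[\mu/\alpha,\ \mu]$.

The space used is $O\big(b(\log\log b)^3/\log b+\log n\big)$, where $b=\Theta(n/\alpha^2)$. For $\alpha\le n^{1/2-\varepsilon}$ we have $\log b=\Theta(\log n)$, which gives the stated bound. ∎
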